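# Universality of the Fermi Gas with Resonant Short-Range Interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin-½ fermions in dimension three, interacting through local potentials whose range is negligible compared with the scattering length and with the mean distance between particles.

We first show that, for every number of particles, the Laplacian with two-body contact boundary conditions is essentially self-adjoint. In contrast with the Bose gas, no three- or four-body condition is needed. The resulting Hamiltonian is the strong resolvent limit of Schrödinger operators with rescaled resonant potentials.

Our main result concerns the thermodynamic limit. If the potentials bind no cluster of particles, then, as their range shrinks, the pressure converges to that of the contact model. This holds at every temperature, polarization and nonzero scattering length. In particular, the ground state energy of the dilute gas at resonance is asymptotically $\xi_B$ times that of the free gas, with a constant $\xi_B\in(1/5,1)$ independent of the potentials. This establishes the existence and universality of the Bertsch parameter.

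*MSC 2020: 81Q10; 81V70; 82B10.*

## 1. Introduction

Contact interactions are meant to describe particles whose wavelength is much larger than the range of the forces. They raise two mathematical problems: to construct the Hamiltonian, and to show that it approximates systems with genuine short-range potentials.

For two particles both problems are solved ([AGHH]). They are also solved for any fixed number of particles in dimension one ([BCFT], [GHL]) and two ([DFT], [GH1]). In dimension three the natural boundary condition is
$$\psi\sim \text{const}\,\Big(\frac1r+\alpha\Big),\qquad r\to0,\tag{1.1}$$
where $r$ is the distance between two particles and $-1/\alpha$ is the scattering length. For three or more bosons it does not define a stable Hamiltonian ([MF]). Ferretti and Teta [FT] obtain one for every particle number by letting $\alpha$ depend on the positions of the other particles, through a three-body and a four-body term. Their model therefore contains data beyond the scattering length. Such modifications can matter in the thermodynamic limit: a related fermionic model becomes free there ([MS0]).

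For spin-½ fermions, (1.1) alone is expected to determine the physics. Bertsch asked for the ground state of this gas at infinite scattering length (see [B]). The expected energy density at small density $\rho$ is
$$e(\rho)=\xi_B\,\tfrac35(3\pi^2)^{2/3}\rho^{5/3}\,(1+o(1)),\tag{1.2}$$
with $\xi_B$ independent of the potential. The universality hypothesis ([H]) extends this to the whole equation of state. Experiments give $\xi_B\approx0.38$ ([KSCZ]).

Castin and Werner [CW, Section 2] single out two underlying questions: whether the contact model is self-adjoint without further boundary conditions, and whether finite-range models converge to it. Stability is known for $N+1$ fermions ([CDFMT], [MS1]) and for $2+2$ fermions ([MS2]); the latter paper lists the derivation from potentials as open. For fully polarized fermions the zero-range limit is free ([GH2]). The rigorous expansions of the energy of the dilute Fermi gas ([LSS], [GHNS]) concern repulsive potentials, for which the interaction is a lower-order correction. At resonance it changes the leading order, and there is no small coupling.

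In this paper we answer both questions, and we prove (1.2) and the universality of the pressure. The proof has three parts.

- A sum-of-squares identity gives lower bounds for the contact model that are uniform in the particle number.
- In a harmonic trap these bounds yield a Hardy inequality at every multiple collision, strong enough for essential self-adjointness. This gives convergence at fixed particle number.
- To exchange the zero-range and thermodynamic limits, we localize into boxes in a way that rarely separates an interacting pair. The error is controlled by an induction on length scales, in which few-body convergence is needed only up to a fixed number of particles.

Several ingredients come from earlier work. The link between trapped energies and collision exponents is due to Werner and Castin [WC], and the three-body computation follows Efimov [E]. The passage from a Hardy inequality to self-adjointness is an Agmon-type argument as in [NN]. The induction on clusters in Section 5 is in the spirit of the Vugalter–Zhislin method (see [BBV]). Averaging over translated boxes goes back to [CLY], and a bootstrap from few-body to many-body bounds appears, for anyons, in [LS]. As an auxiliary device we use position-dependent boundary conditions, as in [FT].

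We use the following notation.

- Operator inequalities are meant in the sense of forms, and $\langle A\rangle=\langle\psi,A\psi\rangle$.
- $a,b$ are the mutually anticommuting annihilation operators for spin up and spin down. The second quantization $d\Gamma(h)$ acts on both spins.
- $\vartheta$ is a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
- IMS stands for the localization formula of [CFKS, Chapter 3].
- $c,C$ are positive constants that may change from line to line.

## 2. Formulation of the Main Results

Consider $N$ particles of spin up and $M$ of spin down, all of mass $\frac12$. Set $n=N+M$ and
$$z=(z_1,\dots,z_n)=(x_1,\dots,x_N,y_1,\dots,y_M),\qquad \mathscr H_{N,M}=L^2_{\rm asym}(\mathbb R^{3N})\otimes L^2_{\rm asym}(\mathbb R^{3M}).$$
Let $r_{ij}=|x_i-y_j|$ and $\pi_{ij}=\{r_{ij}=0\}$. Let $d_i$ be the distance from $z_i$ to the nearest other particle of the same spin ($\infty$ if there is none), and let $d=\min_id_i$. Every collision of three or more particles lies in $\{d=0\}$.

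A smooth function $\phi$ is called *flat* if $(\nabla_{x_i}-\nabla_{y_j})\phi=0$ on $\pi_{ij}$ for all $i,j$. For $\alpha\in\mathbb R$, let $\mathcal C_\alpha$ be the space of $\psi\in\mathscr H_{N,M}$ with compact support in $\{d>0\}$ which, near each point, have the form
$$\psi=\phi\prod_{(i,j)\in S}\Big(\frac1{r_{ij}}+\alpha\Big),\qquad\phi\text{ flat}.\tag{2.1}$$
Here $S$ is the set of pairs that coincide at that point. On $\mathcal C_\alpha$ we define $\dot{\mathcal H}_\alpha\psi=-\Delta\psi$, computed pointwise off the hyperplanes.

**Theorem 2.1.** *For all $N,M,\alpha$, the operator $\dot{\mathcal H}_\alpha$ is essentially self-adjoint. Its closure satisfies $\mathcal H_\alpha\ge-n\min\{\alpha,0\}^2$.*

Next, let $V,U,W$ be bounded, real, radial and compactly supported, with $V$ and $U$ supported in the unit ball. We assume that $V$ is *resonant*: there is a radial $f\in H^2_{\rm loc}(\mathbb R^3)$ with
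$$(-2\Delta+V)f=0,\qquad f(x)=1/|x|\quad\text{for }|x|\ge1.$$
Set $V_\varepsilon=\varepsilon^{-2}(V+\varepsilon U)(\cdot/\varepsilon)$ and $W_\varepsilon=\varepsilon^{-2}W(\cdot/\varepsilon)$, and define
$$H_\varepsilon=-\Delta+\sum_{i,j}V_\varepsilon(x_i-y_j)+\sum_{i<i'}W_\varepsilon(x_i-x_{i'})+\sum_{j<j'}W_\varepsilon(y_j-y_{j'}),\qquad \alpha=\frac1{8\pi}\int Uf^2.\tag{2.2}$$
We write $H^0_\varepsilon$ when $U=0$. The unscaled Hamiltonian $H_1^0$ is denoted by $H$, or by $H[W]$.

**Theorem 2.2.** *For all $N,M$, one has $H_\varepsilon\to\mathcal H_\alpha$ in the strong resolvent sense as $\varepsilon\to0$. In particular $e^{-itH_\varepsilon}\to e^{-it\mathcal H_\alpha}$ strongly.*

Theorem 2.2 allows the potentials to have bound states. For thermodynamics an assumption is unavoidable: if $H$ has negative spectrum for some $N,M$, then $e(\rho)\le-c\rho$ at low density and (1.2) fails. We assume that $H\ge0$, and that this persists under small changes of $W$.

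Let $\mathcal N_r$ be the number of equal-spin pairs at distance at most $r$. We call $(V,W)$ *non-binding* if for every $r>0$ there is $c>0$ such that
$$H\ge c\,\mathcal N_r\qquad\text{for all }N,M.\tag{2.3}$$
This forces $f>0$, that is, the absence of two-body bound states. Conversely, every such $V$ occurs, for example a square well at its first resonance.

**Proposition 2.3.** *If $f>0$, there are $\lambda,r>0$ such that $(V,W)$ is non-binding whenever $W\ge\lambda1_{|x|\le r}$.*

Let $E_k(N,M,L)$ be the min–max values of the form of $H_\varepsilon$ on functions supported in $[0,L]^{3n}$. For $T>0$ and $\mu\in\mathbb R^2$ define
$$\Omega_\varepsilon(T,\mu,L)=T\log\sum_{N,M,k}e^{-(E_k(N,M,L)-\mu_\uparrow N-\mu_\downarrow M)/T}.$$
At $T=0$ set $\Omega_\varepsilon=\sup_{N,M}(\mu_\uparrow N+\mu_\downarrow M-E_1)$. The same formulas for $\mathcal H_\alpha$ define $\Omega^{(\alpha)}$. Our main result is the following.

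**Theorem 2.4.** *For all $\alpha\in\mathbb R$, $T\ge0$ and $\mu\in\mathbb R^2$, the pressure $P^{(\alpha)}=\lim_{L\to\infty}L^{-3}\Omega^{(\alpha)}$ exists and is finite. If $(V,W)$ is non-binding, then $P_\varepsilon=\lim_{L\to\infty}L^{-3}\Omega_\varepsilon$ exists for small $\varepsilon$ and, with $\alpha$ as in (2.2),*
$$\lim_{\varepsilon\to0}P_\varepsilon(T,\mu)=P^{(\alpha)}(T,\mu).$$

Let $e(\rho)$ be the ground state energy per volume of $H$ in the thermodynamic limit, at density $\rho/2$ for each spin.

**Corollary 2.5.** *There is a constant $\xi_B\in(1/5,1)$ such that (1.2) holds as $\rho\to0$ for every non-binding pair $(V,W)$.*

**Remark 2.1.** The proof gives neither a rate of convergence nor the value of $\xi_B$. The examples of Proposition 2.3 use a repulsion between equal spins. We do not decide whether a non-binding pair with $W=V$ exists.

In Section 3 we estimate the quadratic form of the contact model. Theorems 2.1 and 2.2 are proved in Section 4. Section 5 contains few-body estimates for $H_\varepsilon$. Proposition 2.3 and Theorem 2.4 are proved in Section 6, and Corollary 2.5 in Section 7. The Appendix treats the three-body angular problem.

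## 3. The Quadratic Form $\mathcal Q$

Let $\psi\in\mathcal C_\alpha$ be supported in $\{d>\eta\}$. Choose a smooth $G>0$ on $(0,\infty)$, equal to $1/r+\alpha$ near $0$ and constant for $r\ge\eta/2$. Then
$$\psi=F\phi,\qquad F=\prod_{i,j}G(r_{ij}),\qquad\phi\in C_c^\infty\text{ flat}.\tag{3.1}$$
On the support of $\phi$ each particle enters at most one nonconstant factor, and flatness gives $|\nabla F\cdot\nabla\phi|\le CF$. Hence $\dot{\mathcal H}_\alpha\psi\in L^2$. Integration by parts gives
$$\langle F\phi',\dot{\mathcal H}_\alpha F\phi\rangle=\int\big(F^2\nabla\bar\phi'\cdot\nabla\phi-F\Delta F\,\bar\phi'\phi\big),$$
so $\dot{\mathcal H}_\alpha$ is symmetric.

A *multiplier* is a real flat function, bounded with bounded gradient, and symmetric in the $x$'s and in the $y$'s. Multipliers preserve $\mathcal C_\alpha$, so the IMS formula holds for them.

Up to and including Proposition 3.2, we allow $\alpha$ in (2.1) to be a multiplier. The *charge* $\xi(x)\in\mathscr H_{N-1,M-1}$ of $\psi$ is defined by the expansion
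$$b(x-\tfrac r2)\,a(x+\tfrac r2)\,\psi=\frac1{8\pi}\Big(\frac1{|r|}+\alpha\Big)\xi(x)+O(|r|)\quad\text{in }L^2(dx;\mathscr H_{N-1,M-1}).\tag{3.2}$$
It is a smooth, compactly supported function of $x$, because no third particle approaches a colliding pair. For smooth $\chi$, Green's formula gives
$$\langle-\Delta\chi,\psi\rangle=\langle\chi,\dot{\mathcal H}_\alpha\psi\rangle+\int dx\,\langle b(x)a(x)\chi,\xi(x)\rangle.\tag{3.3}$$
We set
$$\mathcal Q[\psi]=\operatorname{Re}\langle\psi,\dot{\mathcal H}_\alpha\psi\rangle-\frac1{8\pi}\langle\xi,\alpha\xi\rangle.$$
All lower bounds on $\mathcal Q$ come from the next identity.

**Lemma 3.1.** *Let $g_s$, $s\ge0$, be a $C^1$ path of real functions in $L^2(\mathbb R^3)$ with $\int_0^\infty(\|g_s\|^2+\|\dot g_s\|^2)ds<\infty$. For all vectors $\chi,\zeta$ in Fock space,*
$$\begin{aligned}&2\int_0^\infty\!\big(\|a(\dot g_s)\chi\|^2+\|b(\dot g_s)\chi\|^2\big)ds-2\operatorname{Re}\langle b(g_0)a(g_0)\chi,\zeta\rangle+\|\zeta\|^2\!\int_0^\infty\!\|g_s\|^2ds\\&\quad=\frac12\int_0^\infty\!\Big(\|2a(\dot g_s)\chi+b^*(g_s)\zeta\|^2+\|2b(\dot g_s)\chi-a^*(g_s)\zeta\|^2+\|a(g_s)\zeta\|^2+\|b(g_s)\zeta\|^2\Big)ds.\end{aligned}\tag{3.4}$$

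*Proof.* Expand the squares on the right. Use $\|a(g)\zeta\|^2+\|a^*(g)\zeta\|^2=\|g\|^2\|\zeta\|^2$, the same relation for $b$, and
$$b(g_0)a(g_0)=-\int_0^\infty\big(b(g_s)a(\dot g_s)-a(g_s)b(\dot g_s)\big)ds.\qquad\square$$

Let $p_s^x=e^{s\Delta}\delta_x$ be the heat kernel, and define
$$u_s(x)=2a(-\Delta p_s^x)\psi,\qquad e_s(x)=u_s(x)-b^*(p_s^x)\xi(x).$$

**Proposition 3.2.** *Let $\psi\in\mathcal C_\alpha$.*

*(i) Let $h=k^2+m(k)$ be a Fourier multiplier, with $m$ bounded and radial and $h\ge ck^2$. Then*
$$\mathcal Q[\psi]+\langle d\Gamma(m)\rangle\ge\frac\tau{8\pi}\|\xi\|^2,\qquad\tau=\frac1{2\pi^2}\int\Big(\frac1{k^2}-\frac1{h(k)}\Big)dk.$$

*(ii) One has $\displaystyle\int_0^\infty ds\int dx\,\big(\|e_s(x)\|^2+\|b(p_s^x)\xi(x)\|^2\big)\le2\mathcal Q[\psi]$.*

*(iii) There is a universal $\tau_*>0$ such that $\mathcal Q[\psi]+\langle\frac14|z|^2-\frac9{10}n\rangle\ge\frac{\tau_*}{8\pi}\|\xi\|^2$.*

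*Proof.* In (ii) take $h=-\Delta$. In (iii) take $h=-\Delta+m$ with $m=\frac14x^2-\frac9{10}$, so that $h\ge\frac35$, and write $\tau=\tau_*$. For $\delta>0$ let
$$g^x=e^{-\delta h}\delta_x,\qquad\kappa^0_\delta=(16\pi^{3/2}\sqrt\delta)^{-1}.$$

*Step 1.* We show that, for $\chi$ in the domain of $d\Gamma(h)$ and square-integrable $\zeta(x)$ of compact support,
$$\langle\chi,d\Gamma(h)\chi\rangle-2\operatorname{Re}\int dx\,\langle b(g^x)a(g^x)\chi,\zeta(x)\rangle+\kappa_\delta\|\zeta\|^2\ge0,\tag{3.5}$$
with a constant $\kappa_\delta=\kappa_\delta^0-\tau/8\pi+o(1)$.

In cases (i) and (ii), take the paths $g_s^x=\exp(-she^{2\delta h})g^x$. In Fourier space one finds
$$2\int dx\int_0^\infty ds\,|\dot g_s^x\rangle\langle\dot g_s^x|=h,\qquad\kappa_\delta:=\int_0^\infty\|g_s^x\|^2ds=\int\frac{e^{-4\delta h}}{2h}\frac{dk}{(2\pi)^3}.$$
This $\kappa_\delta$ has the stated asymptotics. Integrating (3.4) over $x$ gives (3.5), with the integral of the right side of (3.4) as remainder.

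In case (iii), let $w(x)=e^{-x^2/2}$ and $B=\int w(x)|g^x\rangle\langle g^x|dx$. For $j\in\mathbb N$ set $h_j=\min\{h,j\}$ and
$$\Phi_j=\frac1j+\int_0^\infty e^{-th_j}Be^{-th_j}dt,\qquad A=(2\Phi_j)^{-1},\qquad g_s^x=e^{-sw(x)A}g^x.$$
Since $B\le h_j\Phi_j+\Phi_jh_j$,
$$2\iint|\dot g_s^x\rangle\langle\dot g_s^x|=2\int_0^\infty Ae^{-sA}Be^{-sA}A\,ds\le\int_0^\infty e^{-sA}(Ah_j+h_jA)e^{-sA}ds=h_j\le h.$$
Moreover $\int\|g^x_s\|^2ds=\langle g^x,\Phi_jg^x\rangle/w(x)$.

By Mehler's formula, the semigroup of $-\Delta+\frac14x^2$ is
$$K_t=e^{-\gamma x^2}e^{(\sinh t)\Delta}e^{-\gamma x^2},\qquad\gamma=\tfrac14\tanh\tfrac t2.\tag{3.6}$$
A Gaussian integration gives $\int K_t(x,y)^2w(y)dy=(4\pi(e^{2t}-1))^{-3/2}w(x)$. Integrating (3.4) and letting $j\to\infty$, we obtain (3.5) with
$$\kappa_\delta=\int_{2\delta}^\infty e^{9t/5}\big(4\pi(e^{2t}-1)\big)^{-3/2}dt.$$
With $e^{2t}$ in place of $e^{9t/5}$, this integral equals $(4\pi)^{-3/2}(e^{4\delta}-1)^{-1/2}=\kappa_\delta^0+o(1)$. The stated asymptotics thus hold with
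$$\tau_*=8\pi\int_0^\infty(e^{2t}-e^{9t/5})\big(4\pi(e^{2t}-1)\big)^{-3/2}dt>0.$$

*Step 2.* Averaging (3.2) against two heat kernels gives, in $L^2$,
$$b(p_t^x)a(p_t^x)\psi=\frac1{8\pi}\big((2\pi t)^{-1/2}+\alpha\big)\xi(x)+o(1).$$
The map on the left has norm $O(t^{-3/4})$. Replacing $e^{t\Delta}$ by $e^{-th}$ changes $\psi$ by $O(t)$ in $L^2$. In case (iii), by (3.6), it also changes $t$ by $O(t^3)$ and multiplies the result by $e^{9t/5-2\gamma x^2}$. These changes contribute $o(1)$, so
$$b(e^{-\delta h}g^x)\,a(e^{-\delta h}g^x)\psi=\Big(\kappa_\delta^0+\frac\alpha{8\pi}\Big)\xi(x)+o(1).\tag{3.7}$$

*Step 3.* Let $\psi_\delta=e^{-\delta d\Gamma(h)}\psi$. Apply (3.5) with $\chi=\psi_\delta$ and $\zeta(x)=e^{-\delta d\Gamma(h)}\xi(x)$, and call $I_\delta$ the integral that appears there. We have $a(g)e^{-\delta d\Gamma(h)}=e^{-\delta d\Gamma(h)}a(e^{-\delta h}g)$, and likewise for $b$. Therefore (3.3), tested with $\psi_{2\delta}$, and (3.7) give
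$$\langle\psi_\delta,d\Gamma(h)\psi_\delta\rangle=\langle\psi_{2\delta},(\dot{\mathcal H}_\alpha+d\Gamma(m))\psi\rangle+I_\delta,\qquad I_\delta=\kappa^0_\delta\|\zeta\|^2+\frac{\langle\xi,\alpha\xi\rangle}{8\pi}+o(1).$$
The terms containing $\kappa_\delta^0$ cancel in (3.5), whose left side thus tends to $\mathcal Q[\psi]+\langle d\Gamma(m)\rangle-\frac\tau{8\pi}\|\xi\|^2$. This proves (i) and (iii).

For $h=-\Delta$ and $s>0$, we have $g^x_s\to p_s^x$ and $\dot g_s^x\to\Delta p_s^x$ in $L^2$ as $\delta\to0$. Fatou's lemma, applied to the remainder, gives (ii). $\square$

From now on $\alpha$ is constant. For $m=\lambda\ge0$, part (i) reads
$$\mathcal Q[\psi]+\lambda n\|\psi\|^2\ge\frac{\sqrt\lambda}{8\pi}\|\xi\|^2.$$
The choices $\lambda=\min\{\alpha,0\}^2$ and $\lambda=4\alpha^2$ give, respectively,
$$\dot{\mathcal H}_\alpha\ge-n\min\{\alpha,0\}^2,\qquad\mathcal Q[\psi]\le\langle2\dot{\mathcal H}_\alpha+4\alpha^2n\rangle.\tag{3.8}$$

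The next estimate shows that particles of equal spin stay apart, uniformly in their number.

**Proposition 3.3.** *For every $\alpha$ and $\delta>0$ there is $C$, independent of $N,M$, such that $\sum_id_i^{-1}\le\delta\dot{\mathcal H}_\alpha+Cn$.*

*Proof.* Let $\|\psi\|=1$, $\mathcal E=\mathcal Q[\psi]+n$ and $0<r\le1$. Let $\Theta_x$ be the projection onto configurations with at least one up particle in the ball $B(x,r)$. For Fock-valued $v$ set
$$[v]^2=\sup_{t\in\mathbb R^3}\int\|\Theta_{x+t}v(x)\|^2dx.$$
This seminorm is translation invariant and bounded by the $L^2$ norm. In particular $[k*v]\le\|k\|_1[v]$.

With $p=p^x_s$ we have $\|p\|^2\xi=b(p)(u_s-e_s)+b^*(p)b(p)\xi$. Each $\Theta$ commutes with $b$ and $b^*$, so
$$\|p\|\,\|\Theta\xi\|\le\|\Theta u_s\|+\|e_s\|+\|b(p)\xi\|.$$
Since $\Theta a(g)=\Theta a(g)\Theta$, we have $\|\Theta u_s\|\le Cs^{-7/4}\|\Theta\psi\|$. Also $\int\|\Theta_x\psi\|^2dx\le Cr^3n$ and $\|p\|^2=(8\pi s)^{-3/2}$. Square the last display, integrate over $x$ and over $s\in[t,2t]$, and use Proposition 3.2(ii). This gives $[\xi]^2\le C(t^{-2}r^3+t^{1/2})\mathcal E$.

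Choosing $t=r^{6/5}$, we deduce
$$[u_s]\le\|e_s\|_{L^2}+Cs^{-3/4}r^{3/10}\mathcal E^{1/2}.\tag{3.9}$$
For $s\ge1$ we use instead $[u_s]\le\|u_s\|_{L^2}\le C\sqrt n/s$.

Now let $v(y)=a(y)\psi$, so that $v=\int_0^\infty p_s^0*u_s\,ds$. Let $n_B$ count the up particles in $B=B(x,r)$. By the Pauli principle,
$$\int_B\|\Theta_xv\|^2=\langle n_B1_{n_B\ge2}\rangle,\qquad\frac1{|B|}\Big\|\int_B\Theta_xv\Big\|^2\le\langle1_{n_B\ge2}\rangle.$$
It follows that
$$\langle n_B1_{n_B\ge2}\rangle\le\frac1{|B|}\int_B\int_B\|\Theta_x(v(y)-v(y'))\|^2dy\,dy'.$$
Let $\nu_r$ be the expected number of up particles with $d_i\le r$. Integrating over $x$ gives
$$\nu_r^{1/2}\le C\sup_{|t|\le2r}[v(\cdot+t)-v]\le C\int_0^\infty\min\{1,rs^{-1/2}\}[u_s]\,ds.$$
By (3.9), Cauchy–Schwarz and Proposition 3.2(ii), the right side is at most $C(r\sqrt{1+|\log r|}+r^{4/5})\mathcal E^{1/2}$. Thus $\nu_r\le Cr^{8/5}\mathcal E$, and the same holds for spin down.

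Integration against $r^{-2}dr$ yields $\langle\sum_id_i^{-1}\rangle\le C\mathcal E$, with $C$ independent of $\alpha$. By dilation, $\langle\sum_id_i^{-1}\rangle\le C(t\mathcal Q[\psi]+n/t)$ for all $t>0$. Now use (3.8). $\square$

## 4. Self-Adjointness and the Zero-Range Limit

Write $\mathbb R^{3n}=\mathbb R^3\oplus\mathbb R^D$, with $D=3n-3$. Let $X=n^{-1/2}\sum z_i$ be the coordinate in the first factor, and $(R,\omega)$ polar coordinates in the second. Then $|z|^2=X^2+R^2$. Smooth functions of $X$ and $R^2$ are flat, being symmetric in all the particles.

**Proposition 4.1.** *Let $\max\{N,M\}\ge2$. There is $R_0>0$, with $R_0=\infty$ if $\alpha=0$, such that every $\psi\in\mathcal C_\alpha$ supported in $\{R\le R_0\}$ satisfies*
$$\langle\dot{\mathcal H}_\alpha\rangle\ge\|\nabla_X\psi\|^2+\Big\|\Big(\partial_R+\frac{D-2}{2R}\Big)\psi\Big\|^2+\|R^{-1}\psi\|^2.$$

*Proof.* Let $\Lambda=-\Delta_{S^{D-1}}+(D-2)^2/4$, computed pointwise off the hyperplanes. Conjugation by $R^{(D-2)/2}$ turns $-\Delta$ into
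$$-\Delta_X-\partial_R^2-R^{-1}\partial_R+R^{-2}\Lambda,$$
with measure $R\,dR\,dX\,d\omega$. It therefore suffices to prove
$$\operatorname{Re}\langle u,\Lambda u\rangle\ge\|u\|^2\tag{4.1}$$
for each slice $u(\omega)=\psi(X_1,R_1,\omega)$ with $|\alpha|R_1$ small.

If $NM=0$, then $\Lambda\ge9/4$; for $n=2$ this uses that $u$ is odd. The cases $(2,1)$ and $(1,2)$ are treated in the Appendix. Let then $n\ge4$.

The infimum of
$$\int\Big(|\nabla\chi|^2+\Big(\frac1{R^2}+\frac{X^2+R^2}4\Big)\chi^2\Big)R\,dR\,dX$$
over normalized $\chi\in C_c^\infty(\mathbb R^3\times(0,\infty))$ is $\frac32+2$, with optimizer $Re^{-(X^2+R^2)/4}$. Fix a $\chi$ for which the value is below $3.6$.

The function $\tilde\psi=R^{-(D-2)/2}\chi u$ has the form (2.1), with the variable parameter $\tilde\alpha=\alpha R_1/R$ on its support. If $|\alpha|R_1$ is small, then $|\tilde\alpha|\le\tau_*$ there, and Proposition 3.2(iii) gives
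$$\operatorname{Re}\big\langle\tilde\psi,(\dot{\mathcal H}_{\tilde\alpha}+\tfrac14|z|^2)\tilde\psi\big\rangle\ge\tfrac9{10}n\|\tilde\psi\|^2\ge3.6\,\|\tilde\psi\|^2.$$
This contradicts the choice of $\chi$ unless (4.1) holds. $\square$

By IMS and (3.8), for $\max\{N,M\}\ge2$ and large $\lambda$ we obtain
$$\dot{\mathcal H}_\alpha+\lambda\ge R^{-2}+1\quad\text{on all of }\mathcal C_\alpha.\tag{4.2}$$

*Proof of Theorem 2.1.* The lower bound is (3.8). We prove essential self-adjointness by induction on $n$. For $n\le1$ it is clear. For $N=M=1$, the relative operator is a one-dimensional symmetric extension of $-2\Delta$ on $C_c^\infty(\mathbb R^3\setminus\{0\})$. The latter has deficiency indices $(1,1)$ ([AGHH]), so the claim holds.

Let $\max\{N,M\}\ge2$. For later use we treat $\dot{\mathcal H}_\alpha+\beta R^{-2}$ with any $\beta\ge0$. Let $u$ be orthogonal to the range of $\dot{\mathcal H}_\alpha+\beta R^{-2}+\lambda$, with $\lambda$ large. We must show that $u=0$. Let $\mathscr D$ be the completion of $\mathcal C_\alpha$ in the form norm of $\dot{\mathcal H}_\alpha$. By IMS, multipliers act boundedly on $\mathscr D$.

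*Step 1: $\chi u\in\mathscr D$ for every multiplier $\chi$ with compact support in $\{R>0\}$.* Fix a configuration with $R>0$ and group together the particles that coincide. There are at least two clusters. By induction, the sum $\mathcal H'$ of the cluster Hamiltonians is essentially self-adjoint on the tensor product $\mathcal C'$ of their cores. In the cluster coordinates $(X_k,R_k)$ set
$$\chi=\prod_k\vartheta(|X_k-X_k^0|/\eta)\,\vartheta(R_k/\eta),$$
where $X_k^0$ refers to the fixed configuration. Take $\eta$ so small that different clusters remain separated on the support.

We claim that
$$\|[\mathcal H',\chi]\varphi\|^2\le C\langle\varphi,(\mathcal H'+\lambda)\varphi\rangle,\qquad\varphi\in\mathcal C'.\tag{4.3}$$
The commutator contains only the derivatives $\nabla_{X_k}$ and $\partial_{R_k}$. After multiplying $\varphi$ by a slightly larger cutoff, these are controlled by Proposition 4.1, if $\eta$ is small. For a single particle or a cluster of type $(1,1)$, the center of mass separates off. In the latter case $\partial_{R_k}$ occurs only away from the hyperplane, where the form is the Dirichlet integral. This proves (4.3).

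The antisymmetrization of $\chi\varphi$ belongs to $\mathcal C_\alpha$. The equation for $u$ and (4.3) therefore give
$$|\langle\chi u,(\mathcal H'+\lambda)\varphi\rangle|\le C\langle\varphi,(\mathcal H'+\lambda)\varphi\rangle^{1/2}.$$
Since $\mathcal H'$ is essentially self-adjoint, $\chi u$ lies in its form domain. Approximate $\chi u$ by elements of $\mathcal C'$, multiply them by a slightly larger cutoff, and antisymmetrize. This shows that $\chi^su\in\mathscr D$, where $\chi^s$ is the symmetrization of $\chi$. A finite covering completes the step.

*Step 2.* By Step 1 we may test the equation for $u$ with $\chi^2u$. The IMS formula and (4.2) give
$$\int\chi^2(R^{-2}+1)|u|^2\le\int|\nabla\chi|^2|u|^2.$$
Take $\chi=\frac R{1+R}(1-\vartheta(R/\delta))\vartheta(\delta|z|)$, whose gradient is bounded uniformly in $\delta$. As $\delta\to0$, dominated convergence gives
$$\int\frac{1+R^2}{(1+R)^2}|u|^2\le\int\frac{|u|^2}{(1+R)^4}.$$
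Hence $u=0$. $\square$

*Proof of Theorem 2.2.* Let $f^{(\varepsilon)}$ be the regular radial solution of $(-2\Delta+V+\varepsilon U)f^{(\varepsilon)}=0$, normalized to equal $1/|x|+c_\varepsilon$ for $|x|\ge1$. It converges to $f$ in $C^1_{\rm loc}$, and Green's formula gives $8\pi c_\varepsilon=\varepsilon\int Uff^{(\varepsilon)}$.

Thus $f_\varepsilon=\varepsilon^{-1}f^{(\varepsilon)}(\cdot/\varepsilon)$ solves $(-2\Delta+V_\varepsilon)f_\varepsilon=0$. It equals $1/r+\alpha_\varepsilon$ for $r\ge\varepsilon$, where $\alpha_\varepsilon\to\alpha$, and it satisfies $|f_\varepsilon|+r|\nabla f_\varepsilon|\le C/r$ for $r\le1$.

Given $\psi=F\phi$ as in (3.1), fix a small $\eta'$ and set
$$G_\varepsilon=G+\vartheta(r/\eta')\,(f_\varepsilon-1/r-\alpha),\qquad\psi_\varepsilon=\phi\prod_{i,j}G_\varepsilon(r_{ij})\in H^2.$$
For small $\varepsilon$ the terms $W_\varepsilon$ vanish on the support of $\phi$. The function $(-2\Delta+V_\varepsilon)G_\varepsilon$ vanishes for $r\le\eta'$ and converges uniformly. By flatness, $|\psi_\varepsilon|+|H_\varepsilon\psi_\varepsilon|\le CF$ on the support of $\phi$. Dominated convergence gives
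$$\psi_\varepsilon\to\psi,\qquad H_\varepsilon\psi_\varepsilon\to\mathcal H_\alpha\psi,\qquad\operatorname{supp}\psi_\varepsilon\subset\operatorname{supp}\psi.\tag{4.4}$$
It follows that $(H_\varepsilon-i)^{-1}(\mathcal H_\alpha-i)\psi\to\psi$. By Theorem 2.1 the vectors $(\mathcal H_\alpha-i)\psi$ are dense, which proves the theorem. $\square$

**Lemma 4.2.** *Let $\beta\ge0$, with $\beta=0$ if $N,M\le1$. Suppose that $K_\varepsilon=H_\varepsilon+\beta R^{-2}$ is bounded below uniformly in $\varepsilon$, and let $K$ be the closure of $\dot{\mathcal H}_\alpha+\beta R^{-2}$. If $u_\varepsilon\to u$ in $L^2$, then $\liminf\langle u_\varepsilon,K_\varepsilon u_\varepsilon\rangle\ge\langle u,Ku\rangle$.*

*Proof.* After adding a constant, all the operators are positive. For $\psi\in\mathcal C_\alpha$, expand $\langle u_\varepsilon-\psi_\varepsilon,K_\varepsilon(u_\varepsilon-\psi_\varepsilon)\rangle\ge0$ and use (4.4). The lower limit is then at least $2\operatorname{Re}\langle u,K\psi\rangle-\langle\psi,K\psi\rangle$. Take the supremum over the core $\mathcal C_\alpha$. $\square$

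## 5. Few-Body Estimates for Short-Range Potentials

From now on we assume $f>0$, so that $f$ is comparable to $(1+|x|)^{-1}$.

**Lemma 5.1.** *There are $C_0,C$, independent of $N,M$, with the following property. If $\psi\in H^1$ is supported in $\{d\ge\eta\}$, with $\eta\ge C_0\varepsilon$, and if $\varepsilon\le\rho\le\eta/4$, then*
$$\int_{r_{ij}\le\rho}|\psi|^2\le C\rho\eta\,\langle H_\varepsilon^0+Cn\eta^{-2}\rangle.$$

*Proof.* Write $\psi=F\phi$, with $F$ the product in (3.1). This time take $G=f_\varepsilon$ for $r\le\eta/4$, constant for $r\ge\eta/2$, and with $|\Delta G|\le C\eta^{-2}G$ in between. Then
$$\int F^2|\nabla\phi|^2\le\langle H_\varepsilon^0+Cn\eta^{-2}\rangle.$$
On the part of the support where $r_{ij}\le\eta/4$, the factor $F/G(r_{ij})$ does not depend on $x_i,y_j$. It remains to check that, in $\mathbb R^3$,
$$\int_{|r|\le\rho}\frac{|\phi|^2}{(\varepsilon+|r|)^2}\le C\rho\int_{|r|\le\eta/4}\frac{\eta|\nabla\phi|^2+\eta^{-1}|\phi|^2}{(\varepsilon+|r|)^2}.$$
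For the region $|r|\ge\varepsilon$, this is the one-dimensional Sobolev inequality along rays. The ball $|r|\le\varepsilon$ is compared with the shell $\varepsilon\le|r|\le2\varepsilon$ by Poincaré's inequality. $\square$

**Lemma 5.2.** *Let $\varepsilon\le1$, and suppose that $K_\varepsilon=H^0_\varepsilon+\beta R^{-2}\ge0$ for some $\beta\ge0$. Then, with $C$ independent of $N,M,\varepsilon$,*
$$(1-\Delta)^{1/6}\le Cn^3\big(K_\varepsilon+(\varepsilon+d)^{-1}+1\big).$$

*Proof.* Let $\mathcal E$ be the expectation in $\psi$ of the last bracket. Let $\rho_0$ be a small constant. For $\varepsilon\le\rho\le\rho_0$ put $\eta=\sqrt\rho$. Take $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, with $\chi$ and $\sqrt{1-\chi^2}$ Lipschitz. Define
$$\psi'=\chi(d/\eta)\psi,\qquad\psi''=\chi(\min r_{ij}/\rho)\psi'.$$
Clearly $\|\psi-\psi'\|^2\le3\eta\mathcal E$. By IMS and positivity, $\langle\psi',K_\varepsilon\psi'\rangle\le C\eta^{-2}\mathcal E$. Lemma 5.1 then gives $\|\psi'-\psi''\|^2\le Cn^3\rho\eta^{-1}\mathcal E$. The pair potentials vanish on the support of $\psi''$, so IMS also gives $\|\nabla\psi''\|^2\le C\rho^{-2}\mathcal E$.

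For $\rho<\varepsilon$ we have directly $\|\nabla\psi\|^2\le Cn^2\rho^{-2}\mathcal E$. In both cases
$$\|1_{-\Delta>k^2}\psi\|^2\le Cn^3\mathcal E\,\big(\rho^{1/2}+(\rho k)^{-2}\big).$$
For $k\ge1$, the choice $\rho=\rho_0k^{-4/5}$ makes this $O(n^3\mathcal Ek^{-2/5})$. Since $\frac13<\frac25$, integration over $k$ proves the claim. $\square$

We say that $W$ has the *Hardy property* for $(N,M)$ if
$$H[W]\ge c\,(1+d)^{-2}\quad\text{on }\mathscr H_{N,M}$$
for some $c>0$, which may depend on $N,M$. For $N,M\le1$ this holds because $f>0$.

**Proposition 5.3.** *Let $\max\{N,M\}\ge2$, and suppose that $W$ has the Hardy property for all proper subsystems. Then there are $c,C,r>0$ such that $H\ge c(1+d)^{-2}-C\mathcal N_r$ on $\mathscr H_{N,M}$.*

*Proof.* For large $R$, every configuration splits into two groups at distance at least $cR$. Use the corresponding Ruelle–Simon partition of unity ([CFKS]), chosen symmetric within each group. The hypothesis gives, for some $\beta$,
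$$H\ge c(1+d)^{-2}-\beta(1+R)^{-2}.\tag{5.1}$$
By scaling, $K_\varepsilon=H^0_\varepsilon+\beta R^{-2}\ge c(\varepsilon+d)^{-2}$.

Fix $S>1$. We claim that, for small $\varepsilon$, one has $H_\varepsilon^0\ge\frac12R^{-2}$ on functions supported in $\{1\le R\le S,\ |X|\le S^2\}$. Otherwise there is a normalized sequence of counterexamples with $\varepsilon\to0$. By Lemma 5.2 a subsequence converges in $L^2$. By Lemma 4.2 and Proposition 4.1, its limit satisfies
$$(1+\beta)\langle R^{-2}\rangle\le(\tfrac12+\beta)\langle R^{-2}\rangle,$$
which is impossible.

Now scale back, and localize in $\log R$ and in $X$. The IMS error is at most $C((\log S)^{-2}+S^{-2})R^{-2}$. For large $S$ we obtain, with some $R_1$,
$$H\ge\tfrac14(1+R)^{-2}-C1_{R\le R_1}.$$
Since $1_{R\le R_1}\le\mathcal N_{2R_1}$, a convex combination with (5.1) proves the claim. $\square$

**Remark 5.1.** Induction on $n$ gives two consequences. First, a non-binding pair has the Hardy property for all $N,M$. Second, for every $n_0$ there is $W\ge0$ with the Hardy property for all $n\le n_0$: start from $W=0$ and add $C1_{|x|\le r}$ at each step.

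The localization errors of the next section are measured by
$$\mathcal U_\varepsilon=\sum_{i=1}^n\frac1{\varepsilon+d_i}+\frac1\varepsilon\,\#\{i<j:|z_i-z_j|\le\varepsilon\},\qquad\mathcal U=\mathcal U_1.$$

**Proposition 5.4.** *There is $A_0$, depending only on $V$, with the following property. Let $W$ have the Hardy property for $(N,M)$, and fix a cube in $\mathbb R^3$. Then, for small $\varepsilon$, one has $H_\varepsilon^0\ge2\mathcal U_\varepsilon-A_0n$ on functions with all particles in that cube.*

*Proof.* Let $\mathcal V_\varepsilon=\varepsilon^{-1}\sum_{i,j}1_{r_{ij}\le\varepsilon}$, and fix $\delta>0$. Take a partition of unity in the variable $d$, subordinate to $\{d\ge\delta\}$, to $\{d\le4C_0\varepsilon\}$, and to dyadic shells in between. Its IMS error is at most $C(\varepsilon+d)^{-2}$. Bound $\mathcal V_\varepsilon$ by $n^2/\varepsilon$ on the innermost piece, and use Lemma 5.1 with $\rho=\varepsilon$ on the others. Together with the Hardy property, this gives
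$$\mathcal V_\varepsilon\le C_n\delta\big(H_\varepsilon^0+(\varepsilon+d)^{-2}+\delta^{-2}\big)\le C_n'\delta(H_\varepsilon^0+\delta^{-2}).$$
The operator $H_\varepsilon:=H^0_\varepsilon-4\mathcal V_\varepsilon$ thus satisfies $H_\varepsilon\ge\frac12H_\varepsilon^0-C$. It has the form (2.2) with $U=-4\cdot1_{|x|\le1}$, so the corresponding $\alpha$ depends only on $V$.

For any $m>0$,
$$\mathcal U_\varepsilon-\mathcal V_\varepsilon\le\sum_i\min\{d_i^{-1},m\}+C_n(m^{-1}+\varepsilon)(\varepsilon+d)^{-2}.$$
For large $m$ and small $\varepsilon$, the Hardy property therefore gives
$$H_\varepsilon^0-2\mathcal U_\varepsilon\ge\tfrac12H_\varepsilon-2\sum_i\min\{d_i^{-1},m\}.$$
By Lemma 5.2, normalized sequences in the cube on which the right side is bounded are precompact. By Lemma 4.2, the lower limit of its ground state energy is at least that of $\frac12\mathcal H_\alpha-2\sum_id_i^{-1}$. Proposition 3.3 bounds the latter below by $-(A_0-1)n$, with $A_0$ depending only on $\alpha$. $\square$

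## 6. Proof of the Main Results

The usual IMS localization assigns each particle to a box independently. It would then separate an interacting pair with a probability that does not decrease with the range, and so destroy the resonance. We instead let each up particle tend to follow the nearest down particle.

Let $\|W\|_*$ be the least constant such that, for all configurations,
$$\sum_{\text{equal-spin pairs}}(1+|z_i-z_j|)\,W_-(z_i-z_j)\le\|W\|_*\,\mathcal U.$$
It is finite, because
$$\mathcal N_r\le C_r\,\mathcal U\tag{6.1}$$
uniformly in $N,M$. To see this, tile space by cubes $Q$ of diameter one, and let $m_Q$ count the particles in $Q$ with $d_i\le r$. Then $\mathcal N_r\le C_r\sum_Q\big(m_Q(m_Q-1)+m_Q\big)$, and both sums are controlled by $\mathcal U$.

For $t\in[0,L)^3$ and $q\in\mathbb Z^3$, let $Q_q=t+Lq+[0,L)^3$. A *labelling* $\mathbf q\in(\mathbb Z^3)^n$ assigns a cube to each particle. We write $H^{(q)}$ and $\mathcal U^{(q)}$ for $H$ and $\mathcal U$ of the subsystem with label $q$.

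**Lemma 6.1.** *Let $1\le w_0\le L/10$. For each $t$ there are Lipschitz functions $J_{\mathbf q}(z)$ with $\sum_{\mathbf q}J_{\mathbf q}^2=1$, invariant under simultaneous permutations of positions and labels within each spin. On the support of $J_{\mathbf q}$ one has $\operatorname{dist}(z_i,Q_{q_i})\le3w_0$. If $\mathbb E[A]$ denotes the average over $t$ of $\sum_{\mathbf q}\langle J_{\mathbf q}\psi,AJ_{\mathbf q}\psi\rangle$, then*
$$\mathbb E\Big[\sum_qH^{(q)}\Big]\le\Big\langle H+\frac CL\Big(\mathcal U+\frac n{w_0}\Big)\Big\rangle,\qquad\mathbb E\Big[\sum_q\mathcal U^{(q)}\Big]\ge\Big\langle\mathcal U-\frac CL(\mathcal U+n)\Big\rangle.$$
*The constant $C$ depends only on upper bounds for $\|V\|_\infty$ and $\|W\|_*$.*

*Proof. Construction.* Let $\delta^\uparrow(x)$ and $\delta^\downarrow(x)$ be the distances from $x$ to the second nearest particle of the given spin, counting a particle located at $x$. Set
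$$w(x)=\min\{w_0,\,1+\delta^\uparrow(x),\,1+\delta^\downarrow(x)\},\qquad w_i=w(z_i).$$
Then $w$ is $1$-Lipschitz in $x$, $1\le w_i\le1+d_i$, and $|\nabla_zw_i|\le\sqrt2$. Let $j_i\in\ell^2(\mathbb Z^3)$ be the normalization of the vector with entries $(1-\operatorname{dist}(z_i,Q_q)/w_i)_+$.

For a down particle set $J_i=j_i$. For an up particle, let $k$ be a nearest down particle and set
$$\theta_i=\Big(1-\frac{1+|z_i-z_k|}{w_i}\Big)_+.$$
If $\theta_i>0$, then $k$ is unique. Given the down labels, let $J_i$ be the normalization of $\theta_ie_{q_k}+(1-\theta_i)j_i$, where $(e_q)$ is the standard basis. This vector has norm at least $2^{-1/2}$.

Finally, set $J_{\mathbf q}=\prod_iJ_i(q_i)$. We regard $J_{\mathbf q}^2$ as the law of a random labelling.

*Kinetic error.* We have $|\nabla J_i|\le C/w_i$. Moreover, $\theta_i>0$ implies $|z_i-z_k|<w_i$ and $w_k\le2w_i$. This gives the support property. It also shows that, if $z_i$ is farther than $3w_i$ from all faces, its label is almost surely that of its own cube and $\nabla J_i=0$. The complementary set of $t$ has relative measure at most $Cw_i/L$.

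Since the $J_i$ are unit vectors, the cross terms in $\sum_{\mathbf q}|\nabla J_{\mathbf q}|^2$ vanish. The averaged IMS error is thus at most $CL^{-1}\sum_iw_i^{-1}$. We claim that
$$\sum_iw_i^{-1}\le n/w_0+C\sum_i(1+d_i)^{-1}.$$
Let $\delta_i$ be the distance from $z_i$ to the second nearest particle of opposite spin. Only the terms $(1+\delta_i)^{-1}$ with $d_i>2\delta_i$ need an argument. Assign each such $i$ to a nearest particle $k$ of opposite spin; then $d_k\le2\delta_i$. The assignment is injective. Indeed, two particles with the same image are within $2\max\{\delta_i,\delta_{i'}\}$ of each other, which contradicts $d_i>2\delta_i$ or $d_{i'}>2\delta_{i'}$. The claim follows.

*Separated pairs.* For an equal-spin pair at distance $s$, both widths are at most $1+s$. The two labels therefore differ with averaged probability at most $C(1+s)/L$.

Now consider an up particle $i$ and a down particle $k$ at distance at most $1$. If $w_i\le2$, then $w_k\le3$, and the labels differ with averaged probability at most $C/L$. If $w_i>2$, then $k$ is the nearest down particle and $1-\theta_i\le2/w_i$. For each $t$, the labels then differ with probability at most $8/w_i^2$, and only if $z_i$ is within $3w_i$ of a face. The average is again at most $C/L$.

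Summing these probabilities against $V_-$, against $W_-$, and against the terms of $\mathcal U$ proves both inequalities. $\square$

We now carry out the induction on scales. Fix $\nu\ge0$ and consider potentials with $\|W\|_*\le\nu$. Let $A=A_0+1$, and let $S\ge10$ be a constant chosen below. We consider the following two statements, each meant for all $N,M$:
$$(\mathrm{Loc}_\ell)\qquad H\ge\frac2\ell\,\mathcal U-\frac{A_0}{\ell^2}\,n\quad\text{if all particles lie in a cube of side }2S\ell,$$
$$(\mathrm{Glob}_\ell)\qquad H\ge\frac1\ell\,\mathcal U-\frac A{\ell^2}\,n\quad\text{on the whole space}.$$

Apply Lemma 6.1 with $L=S\ell$ and $w_0=L/10$. If $S$ is large, depending only on $V$ and $\nu$, then for $\ell\ge1$ the statement $(\mathrm{Loc}_\ell)$ implies
$$H\ge\frac3{2\ell}\,\mathcal U-\frac A{\ell^2}\,n.\tag{6.2}$$
In particular it implies $(\mathrm{Glob}_\ell)$.

Conversely, divide a cube of side $2S\ell$ into $m=m(A,S)$ cubes of diameter at most $\ell/(32A)$, and set $n_0=4m$. If $\ell\ge32A$, all but $2m$ particles satisfy $1+d_i\le\ell/(16A)$. For $n>n_0$ this gives $\mathcal U\ge8An/\ell$, and so
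$$\frac4\ell\,\mathcal U-\frac{16A}{\ell^2}n\ge\frac2\ell\,\mathcal U.$$
Thus $(\mathrm{Glob}_{\ell/4})$ implies $(\mathrm{Loc}_\ell)$ for $n>n_0$. The number $n_0$ depends only on $V$ and $\nu$.

**Lemma 6.2.** *Suppose that $\|W\|_*\le\nu$ and that $W$ has the Hardy property for all $n\le n_0$. There is $\ell_0$ such that:*

*(a) for all $W'\ge W$ and $\ell\ge\ell_0$, $(\mathrm{Glob}_{\ell/4})$ for $H[W']$ implies $(\mathrm{Loc}_\ell)$ for $H[W']$, and hence (6.2);*

*(b) there are $\lambda,r$ such that $H[W]+\lambda\mathcal N_r$ satisfies (6.2) for all $\ell\ge\ell_0$.*

*Proof.* Apply Proposition 5.4 with $\varepsilon=1/\ell$. It gives $\ell_0\ge32A$ such that $(\mathrm{Loc}_\ell)$ holds for all $n\le n_0$ and $\ell\ge\ell_0$. This remains true for $W'\ge W$, and (a) follows from the discussion above.

For (b), let $r$ be the diameter of a cube of side $8S\ell_0$. For $n\ge3$ particles in such a cube, $\mathcal N_r\ge n^2/12$, while $\mathcal U$ and the potentials are $O(n^2)$. Hence, for large $\lambda$, $(\mathrm{Loc}_\ell)$ holds for all $\ell\in[\ell_0,4\ell_0]$. Now iterate (a). $\square$

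*Proof of Proposition 2.3.* Take $\nu=1$. By Remark 5.1 and Lemma 6.2(b), there is $W_1\ge0$ that has the Hardy property for $n\le n_0$ and satisfies (6.2) for all large $\ell$.

Fix $r>0$. For small $\eta_0$, the potential $W_1-\eta_01_{|x|\le r}$ still satisfies the hypotheses of Lemma 6.2. Let $\ell_1$ be larger than the corresponding $\ell_0$, and so large that $W_1$ satisfies (6.2) at $\ell_1$. By (6.1) there is $\eta\in(0,\eta_0]$ with $\eta\mathcal N_r\le\mathcal U/(2\ell_1)$.

Then $H[W_1]-\eta\mathcal N_r$ satisfies $(\mathrm{Glob}_{\ell_1})$. By Lemma 6.2(a) it satisfies $(\mathrm{Glob}_{4^k\ell_1})$ for every $k$. Letting $k\to\infty$ gives $H[W_1]\ge\eta\mathcal N_r$. So $(V,W)$ is non-binding for every $W\ge W_1$, and $W_1$ is bounded with compact support. $\square$

*Proof of Theorem 2.4.* By Proposition 2.3 and a suitable choice of $U$, every $\alpha$ arises from a non-binding pair. We fix such a pair.

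*Step 1: a uniform bound.* By Remark 5.1, Lemma 6.2(b) applies with $\nu=\|W\|_*$. By (2.3), $H+\lambda\mathcal N_r\le CH$. Scaling with $\delta=\ell\varepsilon$ gives
$$\mathcal U_\varepsilon\le C\delta H_\varepsilon^0+An/\delta\qquad\text{for }\delta\ge\ell_0\varepsilon.$$
Since $H_\varepsilon\ge H_\varepsilon^0-\|U\|_\infty\mathcal U_\varepsilon$, a small fixed $\delta$ yields, for all small $\varepsilon$ and all $N,M$,
$$H_\varepsilon\ge\tfrac12H_\varepsilon^0+\mathcal U_\varepsilon-Cn.\tag{6.3}$$

*Step 2: a fixed cube.* In this step constants may depend on $L,T,\mu$. In a cube of side $L$ one has $\mathcal U_\varepsilon\ge cn^{4/3}-Cn$. Indeed, for large $n$ half of the particles have $d_i\le Cn^{-1/3}$, which suffices when $n\le C'\varepsilon^{-3}$. For larger $n$ there are at least $c\varepsilon^3n^2$ pairs within distance $\varepsilon$, and $\varepsilon^2n^2\ge n^{4/3}$.

Combining this with (6.3) and Lemma 5.2, we get
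$$H_\varepsilon\ge cn^{4/3}+cn^{-4}\sum_i|k_i|^{1/3}-Cn,$$
where $k_i$ is the momentum of particle $i$. By the inequalities of Jensen and Bessel,
$$\sum_ke^{-E_k/T}\le e^{-cn^{4/3}+Cn}\Big(L^3\int e^{-cn^{-4}|k|^{1/3}}dk\Big)^n\le e^{-cn^{4/3}+Cn\log(n+1)}.$$
Thus $\Omega_\varepsilon(T,\mu,L)$ is bounded uniformly in $\varepsilon$. Applied at $(2T,\mu+(1,1))$, this shows that the terms of the partition function at $(T,\mu)$ are at most $Ck^{-2}e^{-n/T}$. At $T=0$, only finitely many $N,M$ contribute.

For fixed $N,M$, Lemmas 5.2 and 4.2 show that $\liminf_\varepsilon E_k(N,M,L)$ is at least the $k$-th min–max value of $\mathcal H_\alpha$ in the same cube. Conversely, trial functions for $\mathcal H_\alpha$ in that cube can be approximated by elements of $\mathcal C_\alpha$. After applying a multiplier of the form $\prod_i\chi(z_i)$, these are supported in a cube of side $L+1$, and (4.4) applies to them. Consequently,
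$$\limsup_{\varepsilon\to0}\Omega_\varepsilon(T,\mu,L)\le\Omega^{(\alpha)}(T,\mu,L)\le\liminf_{\varepsilon\to0}\Omega_\varepsilon(T,\mu,L+1).\tag{6.4}$$

*Step 3: large volumes.* Fill a large cube with smaller ones, separated by more than the range of the potentials. This shows in the usual way ([R]) that the limit $P_\varepsilon$ exists and that, for small $\varepsilon$,
$$P_\varepsilon(T,\mu)\ge(L+2)^{-3}\,\Omega_\varepsilon(T,\mu,L+1).\tag{6.5}$$

For the converse, apply Lemma 6.1 to $V+\varepsilon U$, with side $L/\varepsilon$ and $w_0=1/\varepsilon$, and rescale. By (6.3),
$$\mathbb E\Big[\sum_qH_\varepsilon^{(q)}\Big]\le\Big\langle\Big(1+\frac CL\Big)H_\varepsilon+\frac CLn\Big\rangle,$$
with $C$ independent of $L\ge10$ and of $\varepsilon$. For each $t$, the map $\psi\mapsto(J_{\mathbf q}\psi)_{\mathbf q}$ is an isometry into the tensor product of the Fock spaces over cubes of side $L+6$.

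Apply the last inequality to an eigenbasis of $H_\varepsilon$ in a cube of side $L'$. At most $(L'/L+C)^3$ labels occur. By the inequalities of Jensen and Peierls, the partition function is at most the product of those of the small cubes, at slightly shifted parameters. Letting $L'\to\infty$, we obtain
$$P_\varepsilon(T,\mu)\le L^{-3}\,\Omega_\varepsilon(T_L,\mu_L,L+6),\tag{6.6}$$
where $T_L=(1+C/L)T$ and $\mu_L=\mu+O(1/L)$. At $T=0$ this follows directly from the variational principle.

*Step 4: conclusion.* Let $\overline P$ and $\underline P$ be the upper and lower limits of $L^{-3}\Omega^{(\alpha)}$. All these functions increase in $T$ and $\mu$. By (6.4)–(6.6), $\overline P$ is finite and, for every $\delta>0$,
$$\overline P(T,\mu)\le\liminf_{\varepsilon\to0}P_\varepsilon(T,\mu)\le\limsup_{\varepsilon\to0}P_\varepsilon(T,\mu)\le\underline P\big((1+\delta)T,\mu+(\delta,\delta)\big).$$
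The function $\overline P$ is convex. It is therefore continuous on $\{T>0\}$, and continuous in $\mu$ at $T=0$. Applying the outer inequality at $(T/(1+\delta),\mu-(\delta,\delta))$ and letting $\delta\to0$ gives $\overline P=\underline P$. The same chain then gives $P_\varepsilon\to P^{(\alpha)}$. $\square$

## 7. Comparison with the Free Gas and with BCS Theory

*Proof of Corollary 2.5.* Take $U=0$, $T=0$ and $\mu_\uparrow=\mu_\downarrow=\mu$, and write $P(\mu)$ for the limiting pressure. By dilation invariance,
$$P(\mu)=\varkappa\,P_{\rm free}(\mu),\qquad P_{\rm free}(\mu)=2\int(\mu-k^2)_+\frac{dk}{(2\pi)^3},$$
with a constant $\varkappa$ that does not depend on $V,W$. We show below that $1<\varkappa<5^{3/2}$.

By the usual equivalence of ensembles ([R]), the convex function $\varepsilon^{-5}e(\varepsilon^3\rho)$ is the Legendre transform of $P_\varepsilon$. Pointwise convergence of finite convex functions is locally uniform. Also, $\mu\rho-P(\mu)\to-\infty$ as $|\mu|\to\infty$ for $\rho>0$. Hence the Legendre transforms converge. This is (1.2) with $\xi_B=\varkappa^{-2/3}$.

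*Upper bound on $\varkappa$.* Use Proposition 3.2(i) with $h=\max\{k^2,K^2\}-1$ and $K=1.61$. Then
$$\frac\pi2\,\tau=K-\frac{K^3}{3(K^2-1)}-\frac12\log\frac{K+1}{K-1}>1.61-0.874-0.727>0.$$
Therefore $\mathcal H_0-n\ge-d\Gamma((K^2-k^2)_+)$. For functions supported in a cube of side $L$, the momentum density of each spin is at most $(L/2\pi)^3$, by the Pauli principle. Hence $P(1)\le P_{\rm free}(K^2)$, that is, $\varkappa\le K^5$. Since $K^{10}<118$, we get $\varkappa<5^{3/2}$.

*Lower bound on $\varkappa$.* We use the BCS trial state ([L]; see [BHS] for short-range limits of the BCS functional). A translation-invariant quasi-free state is specified by a real radial pair function $\sigma$ and a momentum distribution $\gamma$ with $\gamma(1-\gamma)=\hat\sigma^2$. Here $\hat\sigma(k)=\int e^{-ikx}\sigma(x)dx$. Cutting the state off smoothly to large cubes gives
$$-P_\varepsilon(1)\le2\int(k^2-1)\gamma\,\frac{dk}{(2\pi)^3}+\int V_\varepsilon\sigma^2+O(\varepsilon),$$
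because $\|V_\varepsilon\|_1+\|W_\varepsilon\|_1=O(\varepsilon)$.

For $0<D<D'$ choose
$$\sigma=\frac D{8\pi}f_\varepsilon+\phi,\qquad\hat\phi=\hat\sigma_0-\frac D{2k^2},\qquad\hat\sigma_0=\frac D{2\sqrt{(k^2-1)^2+D'^2}}.$$
Then $\hat\sigma-\hat\sigma_0=O(\min\{\varepsilon^2,k^{-2}\})$, so $|\hat\sigma|<\frac12$ for small $\varepsilon$. Take the root $\gamma>\frac12$ exactly when $k^2<1$.

The function $\phi$ is bounded, $\nabla\phi\in L^2$, and $f_\varepsilon$ solves the zero-energy equation. Therefore
$$2\|\nabla\sigma\|^2+\int V_\varepsilon\sigma^2=2\|\nabla\phi\|^2+O(\varepsilon).$$
The trial energy thus equals $(2\pi)^{-3}\int(2k^2\gamma^2-2\gamma+2k^2\hat\phi^2)dk+O(\varepsilon)$. Letting $\varepsilon\to0$ and then $D'\to D$, we find
$$P(1)\ge\int\Big(\sqrt{(k^2-1)^2+D^2}-k^2+1-\frac{D^2}{2k^2}\Big)\frac{dk}{(2\pi)^3}.$$
For small $D$ the right side is at least $P_{\rm free}(1)+cD^2\log(1/D)-CD^2$. Hence $\varkappa>1$. $\square$

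Optimizing over $D$ shows that $\xi_B$ is at most the mean-field value, which is numerically $0.59$.

## Appendix. The Three-Body Angular Problem

We prove (4.1) for $(N,M)=(2,1)$; the case $(1,2)$ is symmetric. Here $\Lambda=-\Delta_{S^5}+4$. Use the Jacobi coordinates
$$r=\frac{x_1-y}{\sqrt2},\qquad\varrho=\frac{2x_2-x_1-y}{\sqrt6},$$
with $|r|=\sin\theta$ and $|\varrho|=\cos\theta$ on the sphere. Exchanging $x_1$ and $x_2$ sends $(r,\varrho)$ to $(\frac12r+\frac{\sqrt3}2\varrho,\frac{\sqrt3}2r-\frac12\varrho)$. A point with $\theta=0$ is thus sent to a point with $\theta=\pi/3$, and the direction $\hat\varrho$ changes sign.

Near $\theta=0$ the slice has the form
$$u=q(\hat\varrho)\big(\theta^{-1}+\alpha'\big)+O(\theta),\qquad\alpha'=\sqrt2\,\alpha R_1.$$
Decomposing in total angular momentum, we may assume that $q$ is a spherical harmonic of degree $l$. Let $\varphi_l$ be the bounded solution on $[0,\pi/2]$ of
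$$(\cos^2\theta\,\varphi_l')'=l(l+1)\varphi_l,\qquad\varphi_l(0)=1.$$
By the maximum principle $0\le\varphi_l\le1$, and $-\varphi_l'(0)$ increases with $l$. Explicitly, $\varphi_0=1$ and
$$\varphi_1=\frac2\pi\,\frac{t-\sin t\cos t}{\sin^2t},\qquad t=\frac\pi2-\theta,$$
so that $-\varphi_1'(0)=4/\pi$.

The function $\mathcal G=q(\hat\varrho)\varphi_l(\theta)/\sin\theta$ solves $(\Lambda-1)\mathcal G=4\pi q\,\delta_{\theta=0}$ in the sense of distributions. Let $\mathcal G'$ be its image under the exchange, and set $v=u-\mathcal G+\mathcal G'$. Then $v$ is continuous and antisymmetric. Off the two singular spheres, $(\Lambda-1)v=(\Lambda-1)u\in L^2$. These spheres have codimension three, so $v\in H^2(S^5)$.

On $\theta=0$ we have
$$v=(\alpha'+\gamma_l)\,q,\qquad\gamma_l=-\varphi_l'(0)+(-1)^l\frac2{\sqrt3}\,\varphi_l(\pi/3).$$
Consequently,
$$\langle u,(\Lambda-1)u\rangle=\langle v,(\Lambda-1)v\rangle+8\pi(\alpha'+\gamma_l)\|q\|^2_{L^2(S^2)}.$$
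The first term on the right is nonnegative. Moreover $\gamma_0=2/\sqrt3$, and $\gamma_l\ge4/\pi-2/\sqrt3>1/10$ for $l\ge1$. Hence (4.1) holds whenever $|\alpha'|\le1/10$. $\square$

## References

[AGHH] S. Albeverio, F. Gesztesy, R. Høegh-Krohn, H. Holden, *Solvable Models in Quantum Mechanics*, 2nd ed., AMS, 2005.

[B] G. A. Baker, Neutron matter model, *Phys. Rev. C* 60 (1999), 054311.

[BBV] S. Barth, A. Bitter, S. Vugalter, Decay properties of zero-energy resonances of multi-particle Schrödinger operators and why the Efimov effect does not exist for systems of $n\ge4$ particles, preprint (2019).

[BCFT] G. Basti, C. Cacciapuoti, D. Finco, A. Teta, The three-body problem in dimension one: from short-range to contact interactions, arXiv:1803.08358.

[BHS] G. Bräunlich, C. Hainzl, R. Seiringer, Translation-invariant quasi-free states for fermionic systems and the BCS approximation, *Rev. Math. Phys.* 26 (2014).

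[CDFMT] M. Correggi, G. Dell'Antonio, D. Finco, A. Michelangeli, A. Teta, Stability for a system of $N$ fermions plus a different particle with zero-range interactions, *Rev. Math. Phys.* 24 (2012), 1250017.

[CFKS] H. Cycon, R. Froese, W. Kirsch, B. Simon, *Schrödinger Operators*, Springer, 1987.

[CLY] J. Conlon, E. H. Lieb, H.-T. Yau, The $N^{7/5}$ law for charged bosons, *Commun. Math. Phys.* 116 (1988).

[CW] Y. Castin, F. Werner, The unitary gas and its symmetry properties, arXiv:1103.2851.

[DFT] G. Dell'Antonio, R. Figari, A. Teta, Hamiltonians for systems of $N$ particles interacting through point interactions, *Ann. Inst. H. Poincaré* 60 (1994), 253–290.

[E] V. Efimov, Energy levels of three resonantly interacting particles, *Nucl. Phys. A* 210 (1973).

[FT] D. Ferretti, A. Teta, Hamiltonian for a Bose gas with contact interactions, arXiv preprint (March 2024).

[GH1] M. Griesemer, M. Hofacker, From short-range to contact interactions in two-dimensional many-body quantum systems, arXiv:2103.06834.

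[GH2] M. Griesemer, M. Hofacker, On the weakness of short-range interactions in Fermi gases, arXiv:2201.04362.

[GHL] M. Griesemer, M. Hofacker, U. Linden, From short-range to contact interactions in the 1d Bose gas, arXiv:1908.05705.

[GHNS] E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer, The Huang–Yang conjecture for the low-density Fermi gas, preprint (2025).

[H] T.-L. Ho, Universal thermodynamics of degenerate quantum gases in the unitarity limit, *Phys. Rev. Lett.* 92 (2004), 090402.

[KSCZ] M. Ku, A. Sommer, L. Cheuk, M. Zwierlein, Revealing the superfluid lambda transition in the universal thermodynamics of a unitary Fermi gas, *Science* 335 (2012).

[L] A. J. Leggett, Diatomic molecules and Cooper pairs, in *Modern Trends in the Theory of Condensed Matter*, Springer, 1980.

[LS] D. Lundholm, R. Seiringer, Fermionic behavior of ideal anyons, *Lett. Math. Phys.* 108 (2018).

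[LSS] E. H. Lieb, R. Seiringer, J. P. Solovej, Ground-state energy of the low-density Fermi gas, *Phys. Rev. A* 71 (2005), 053605.

[MF] R. A. Minlos, L. D. Faddeev, On the point interaction for a three-particle system in quantum mechanics, *Soviet Phys. Dokl.* 6 (1962).

[MS0] T. Moser, R. Seiringer, Triviality of a model of particles with point interactions in the thermodynamic limit, *Lett. Math. Phys.* 107 (2017).

[MS1] T. Moser, R. Seiringer, Stability of a fermionic $N+1$ particle system with point interactions, *Commun. Math. Phys.* 356 (2017), 329–355.

[MS2] T. Moser, R. Seiringer, Stability of the $2+2$ fermionic system with point interactions, arXiv:1801.07925.

[NN] G. Nenciu, I. Nenciu, On confining potentials and essential self-adjointness for Schrödinger operators on bounded domains in $\mathbb R^n$, *Ann. Henri Poincaré* 10 (2009).

[R] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.

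[WC] F. Werner, Y. Castin, Unitary gas in an isotropic harmonic trap: symmetry properties and applications, *Phys. Rev. A* 74 (2006), 053604.
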